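\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\theoremstyle{remark}
\newtheorem*{org}{Organization}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\In}{Int}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\sign}{sign}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}

\title{Busemann G-spaces are topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Busemann G-space is a topological manifold, with no assumption on its dimension or on its metric balls.
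The main tools are a power operation in stable cohomotopy and a Radon-type transform that detects Quinn's resolution obstruction.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Busemann \cite{Bu55} introduced \emph{G-spaces} in order to study the geodesics of Finsler geometry without differentiability.
They are the complete, locally compact geodesic spaces in which short geodesics can be prolonged in exactly one way (see Section \ref{sec:g}).
He asked two questions about their topology:

\begin{enumerate}
\item Must a G-space have finite topological dimension?
\item Must a G-space of finite dimension be a topological manifold?
\end{enumerate}

The answer to (2) is yes in dimensions at most four, by work of Busemann, Krakus and Thurston \cite{Bu55,Kr68,Th96}.
The other positive results known to us require a hypothesis on the metric.
Berestovskii \cite{Be77} answered (1) when small balls are convex, and Berestovskii--Halverson--Repov\v s \cite{BHR11} weakened convexity to a uniform starlikeness condition.
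Andreev \cite{An14} answered both questions under nonpositive curvature; see \cite{FGtop,FGfin,FGgeo} for further results under curvature-type assumptions.

The closest earlier result is due to Fujioka and Gu \cite{FGconv}, who proved that a G-space whose small balls are convex is a manifold.
They also gave examples in which both convexity and its starlike substitutes fail.
In this paper we remove the hypothesis altogether.

\begin{thm}\label{thm:main}
Every G-space is a topological manifold.
\end{thm}

Thus both of Busemann's questions have affirmative answers, as does the question at the end of the appendix of \cite{FGconv}.

Unlike \cite{FGconv}, we do not construct distance coordinates.
We verify the hypotheses of the Edwards--Quinn characterization of manifolds in three steps, each of which takes place on a small metric sphere $S$.

First, we show that $S$ admits a stable map of nonzero degree to a standard sphere.
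An operation that turns degree $m$ into degree $(dm^p-m)/p$ improves this to a map of degree one, and such a map bounds the dimension.
Second, we approximate paths in $S$ by arcs lying in level sets of distance functions, and push disks off these arcs.
This yields the disjoint disks property.
Third, we use the functions $d(x,\cdot)$ on $S$ to attach a signature to every homology manifold mapped to a small ball.
The signature of the ball itself is $\pm1$.
On the other hand, controlled surgery shows that it is divisible by the Quinn index.
Hence the index is $1$.

The theorem also removes the convexity assumption from \cite[Corollary 1.3]{FGconv}.
Here a G-space is called \emph{straight} if all of its shortest paths extend to lines.

\begin{cor}\label{cor:glo}
Every sufficiently small open ball around a point of a G-space is homeomorphic to a Euclidean space.
So is every straight G-space.
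\end{cor}

\begin{rem}
Several ingredients have antecedents.
The use of geodesic reflections to move points, and of intersections of two spheres, goes back to Thurston \cite{Th96}.
The operation in the first step is the classical power operation on the Burnside ring.
Mathew--Naumann--Noel \cite{MNN15} use a similar lowering of $p$-adic valuations to prove May's nilpotence conjecture.
The form in the third step is twisted by a free involution, like that of Browder--Livesay \cite{BL67}.
The transform itself is modeled on the Fourier--Sato transform and on the sheaf quantization of the geodesic flow \cite{GKS12}, although no microlocal theory is used.
\end{rem}

\begin{rem}
We do not extend \cite[Corollary 1.2]{FGconv}, which identifies the small metric spheres themselves when balls are convex.
See Question \ref{ques:sph}.
\end{rem}

\begin{org}
Section \ref{sec:pre} collects facts on G-spaces, manifold recognition, and controlled signatures.
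Section \ref{sec:prf} carries out the three steps and deduces Theorem \ref{thm:main} and Corollary \ref{cor:glo}.
\end{org}

\section{Preliminaries}\label{sec:pre}

We write $B(p,r)$ and $\bar B(p,r)$ for open and closed metric balls, and $\bD^k$ and $\bS^k$ for the standard disk and sphere.
An \emph{ENR} is a locally compact, finite-dimensional, separable metric ANR.
Homology is singular, with integer coefficients unless stated otherwise.

\subsection{G-spaces}\label{sec:g}

We use the following form of Busemann's axioms; see \cite{Bu55,BHR11,FGconv}.

\begin{dfn}
A \emph{G-space} is a complete, locally compact metric space such that any two points are joined by a shortest path, and such that each point has a neighborhood $U$ in which shortest paths extend uniquely, as shortest paths, until they reach $\partial U$.
\end{dfn}

Throughout, $X$ is a G-space with more than one point.
Fix $o\in X$.
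Choose $r>0$ so small that any two distinct points of $B(o,100r)$ are joined by a unique shortest path, and that this path extends uniquely to a shortest path longer by $100r$ at each end.
We call the extended path the \emph{line} through the two points.
Thus it makes sense to move a point toward or away from another point by a given length.
By uniqueness and local compactness, these operations are continuous.

Let $[x,y]_\lambda$ be the point with affine parameter $\lambda$ on the line through $x=[x,y]_0$ and $y=[x,y]_1$, with $[x,x]_\lambda=x$.
Put
\[|x|:=d(o,x),\quad \lambda x:=[o,x]_\lambda,\quad \sigma x:=[o,x]_{-1},\quad \pi x:=\frac r{|x|}x\quad(x\ne o),\]
and
\[B:=B(o,r),\qquad D:=\bar B(o,r),\qquad S:=\{x\mid |x|=r\}.\]
Then $D$ is the cone over $S$, and $d(x,\pi x)=\bigl||x|-r\bigr|$.
Nearby points $x,y\in S$ are joined in $S$ by the short path $\pi[x,y]_\lambda$.
Hence $S$ is uniformly locally contractible, and close maps into $S$ are homotopic.

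For $x\in D$, let $L_x$ be the reflection $\sigma$ followed by the reflection in the midpoint of $ox$:
\[L_x(y):=[\tfrac12x,\sigma y]_{-1},\qquad L_x^{-1}(y)=\sigma[\tfrac12x,y]_{-1}.\]
These are mutually inverse local homeomorphisms depending continuously on $x$, with $L_x(o)=x$ and $L_o=\id$.

The involution $\sigma$ is free on $S$.
By compactness, finitely many of the functions $w\mapsto d(v,\sigma w)-d(v,w)$, where $v\in S$, have no common zero on $S$.
Normalizing them, we obtain a map
\begin{equation}\label{eq:h}
h:S\to\bS^{N-1}\subset\R^N,\qquad h(\sigma w)=-h(w).
\end{equation}

\begin{lem}\label{lem:phi}
For $0<|z|\le r/2$ and $w\in S\setminus\{\pi z\}$, there is a path $\Phi_s(z,w)$ in $S$, $0\le s\le 3r/2$, from $w$ to $\sigma\pi z$, continuous in all variables, such that
\[d(z,\Phi_s(z,w))\ge d(z,w).\]
If $w=\sigma\pi z$, the path is constant.
Otherwise the inequality is strict for $s>0$.
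\end{lem}

\begin{proof}
Put $b=\min\{s,r/2\}$.
Move $w$ toward $o$ by $s-b$ to get $w'\ne z$, and then move $w'$ away from $z$ by $s$ to get $y$.
Then $d(z,y)\ge d(z,w)+b$ and $|y|\le r+b$.
Also $|y|\ge r-b$.
This is clear if $s\le r/2$, and otherwise $|y|\ge d(z,w)+r/2-|z|\ge r/2$.
Hence $\Phi_s(z,w):=\pi y$ satisfies
\[d(z,\pi y)\ge d(z,y)-d(y,\pi y)\ge d(z,w).\]
The endpoints are as claimed, and the path is constant if $w=\sigma\pi z$.

Suppose that equality holds for some $s>0$.
Then $\pi y\ne y$ lies between $z$ and $y$, so $o,y,z,w'$ are on one line.
If $w'\ne o$, this forces $w=\sigma\pi z$.
If $w'=o$, then $d(z,w)=d(z,\pi y)=|z|+r$, and again $w=\sigma\pi z$.
\end{proof}

We will use the following elementary observation twice.

\begin{lem}\label{lem:free}
Let a path-connected metric space $Y$ be the union of two open sets $O_1,O_2$.
If a map $f:Y\to Y'$ is null-homotopic on each $O_i$, then $f_*:\pi_1(Y)\to\pi_1(Y')$ factors through a free group.
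\end{lem}

\begin{proof}
The map $f$ extends over the space obtained by attaching cones to $Y$ along $O_1$ and $O_2$.
This space is weakly equivalent to the suspension of $O_1\cap O_2$, so its fundamental group is free.
\end{proof}

\subsection{Manifold recognition}\label{sec:rec}

We quote the following facts on G-spaces.

\begin{thm}[\cite{Bu55,Kr68,Th96,BHR11}]\label{thm:known}
Every G-space is topologically homogeneous.
A G-space of finite dimension $n$ is an ENR homology $n$-manifold, and it is a topological manifold if $n\le4$.
\end{thm}

A space has the \emph{disjoint disks property} if any two maps of $\bD^2$ into it can be approximated by maps with disjoint images.
The \emph{disjoint arc-disk property} is the same condition for a map of $\bD^1$ and a map of $\bD^2$.

\begin{thm}[Daverman \cite{Da81}; see also {\cite[\S26]{Da86}}]\label{thm:dav}
If a locally compact ANR $Y$ has the disjoint arc-disk property, then $Y\times\R$ has the disjoint disks property.
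\end{thm}

Quinn \cite{Qu83,Qu87} associates an integer $q(Y)$, the \emph{resolution obstruction}, to each connected ENR homology manifold $Y$ of dimension at least five.
It does not change when $Y$ is replaced by a nonempty connected open subset.

\begin{thm}[Quinn \cite{Qu87}, Edwards; see \cite{Da86}]\label{thm:eq}
Let $Y$ be a connected ENR homology manifold of dimension at least five.
If $q(Y)=0$ and $Y$ has the disjoint disks property, then $Y$ is a topological manifold.
\end{thm}

We also need the controlled surgery theorem on which the definition of $q$ rests, in its usual relative form.
Let $\mathbb L$ be the $4$-periodic simply connected surgery spectrum.
A homotopy equivalence is a \emph{$\delta$-equivalence over $Y$} if the tracks of both homotopies project to sets of diameter less than $\delta$ in $Y$.

\begin{thm}[\cite{Qu83,Qu87,FP95}; see also \cite{BFMW96,PQR03}]\label{thm:surg}
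Let $Y$ be a compact oriented ENR homology $n$-manifold with collared boundary, let $F$ be a closed, oriented, simply connected manifold, and put $m=n+\dim F$.
A degree one normal map $(M,\partial M)\to(Y,\partial Y)\times F$ from a compact topological manifold has a controlled surgery obstruction in $H_m(Y,\partial Y;\mathbb L)$.
If this obstruction vanishes and $m\ge6$, then for every $\delta>0$ the map is normally bordant, as a map of pairs, to a $\delta$-equivalence of pairs over $Y$.
\end{thm}

These obstructions satisfy the usual composition and product formulas \cite{Ra92}.
When $F$ is a point and $Y$ is connected, $q(\In Y)$ is by definition the image of the obstruction in $H_n(Y,\partial Y;L_0(\Z))=\Z$.
With this choice of sign, the \emph{Quinn index} is $1-8q$.

\subsection{Controlled signatures}\label{sec:sig}

We recall the signature of a Poincar\'e complex controlled over $\R^N$.
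We use sequences in order to avoid keeping track of estimates.

For a locally compact $Z\subset\R^N$, define an additive category $\cA(Z)$ as follows.
An object is a sequence $(V_j)$ of finite-dimensional real vector spaces with bases, each basis vector being labeled by a point of $Z$.
A morphism is a sequence of linear maps whose \emph{propagation}, the largest distance between labels linked by a nonzero matrix entry, tends to zero.
Two morphisms are identified if, for each compact $K\subset Z$, they agree for large $j$ on the basis vectors labeled in $K$.
Transposition is an involution on $\cA(Z)$.

To define a morphism, it suffices to define it and bound its propagation over each compact set for large $j$.
Indeed, one may discard the basis vectors outside a sufficiently slowly growing sequence of compact sets.
In particular, $\cA(Z)$ depends only on the topology of $Z$.

Let $L_d(\cdot)$ be the cobordism group of $d$-dimensional symmetric Poincar\'e complexes, tensored with $\Z[1/2]$.
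These groups are $4$-periodic and are unchanged by idempotent completion \cite{Ra92b}.
We identify $(-1)^n$-symmetric complexes of dimension $d+2n$ with symmetric complexes of dimension $d$ by shifting degrees.

The category $\cA(\R^{k-1}\times[0,\infty))$ is Karoubi filtered by the objects whose labels have last coordinate tending to zero.
This subcategory is equivalent to $\cA(\R^{k-1})$, and the quotient is $\cA(\R^{k-1}\times(0,\infty))\cong\cA(\R^k)$.
The long exact sequence of a Karoubi filtration \cite[\S4]{CP95} provides a homomorphism
\[\partial:L_d(\cA(\R^k))\to L_{d-1}(\cA(\R^{k-1})).\]
It sends a Poincar\'e pair over the closed half-space, with boundary over $\R^{k-1}$, to that boundary.
Applying $\partial$ a total of $N$ times and taking signatures termwise, we get a homomorphism
\[\sig:L_d(\cA(\R^N))\to\Lambda:=\Bigl(\prod_j\Z\Big/\bigoplus_j\Z\Bigr)[1/2]\qquad(d\equiv N\bmod4).\]

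Now consider a sequence $(W,A)=(W_j,A_j)$ of ENR pairs of bounded dimension, with proper maps to $\R^N$.
Let $C(W,A)$ be the relative real chain complex generated by the singular simplices whose images in $\R^N$ have diameter less than $1/j$.
Each simplex is labeled by the image of its barycenter.
Call a sequence of maps or homotopies \emph{controlled} if, over each compact subset of $\R^N$, it is defined for large $j$ and displaces the $\R^N$-coordinate by an amount tending to zero.
We use two standard facts; see \cite{Qu83,FP95} and \cite[\S25]{Ra92}.

\begin{itemize}
\item The complex $C(W,A)$ is chain equivalent to a finite complex in the idempotent completion of $\cA(\R^N)$, because ENR pairs are dominated with arbitrarily small control by polyhedral pairs of bounded dimension.
Controlled maps and homotopies induce chain maps and chain homotopies.
\item Suppose that the $W_j$ are oriented homology $d$-manifolds, and that $\partial W=A\cup A'$ is a decomposition into ENR homology manifolds meeting along their common collared boundary.
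Then cap product with the fundamental class is a chain equivalence $C(W,A)^{d-*}\to C(W,A')$.
\end{itemize}

\begin{lem}\label{lem:unit}
If the underlying complex of an $N$-dimensional symmetric Poincar\'e complex is equivalent to $C(\R^N)$, then its signature is represented by a sequence of signs $\pm1$.
\end{lem}

\begin{proof}
By acyclic carriers, every controlled chain self-map of $C(\R^N)$ is homotopic to multiplication by a sequence of real numbers.
Hence the duality map is the standard one multiplied by a sequence $(c_j)$, with $c_j\ne0$ for large $j$.
Since $2$ is invertible, the duality map determines the symmetric structure.
The map $\partial$ takes the class of $\R^k$ to that of $\R^{k-1}$, so the signature is $\pm(c_j/|c_j|)$.
\end{proof}

\section{Proof}\label{sec:prf}

We keep the notation of Section \ref{sec:g}.
No assumption on the dimension of $X$ is made at the outset.

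\subsection{Finite-dimensionality}\label{sec:fin}

We first find the candidate for the dimension.

\begin{lem}\label{lem:sph}
There is $n\ge1$ such that $S$ is $(n-2)$-connected and $\tilde H_{n-1}(S)\cong\Z$, generated by a map $\bS^{n-1}\to S$.
Moreover, some map from $S$ to a finite polyhedron is injective on $\tilde H_{n-1}$.
\end{lem}

\begin{proof}
If $S$ were $(N-1)$-connected, there would be a map $\bS^N\to S$ that intertwines the antipodal map with $\sigma$.
Its composition with \eqref{eq:h} would contradict the Borsuk--Ulam theorem.
So there is a least $n\ge1$ for which $\pi_{n-1}(S)$ is nontrivial.
By Lemma \ref{lem:phi}, the complement of any point of $S$ is contractible in $S$.
Thus, if $n=2$, Lemma \ref{lem:free} shows that $\pi_1(S)$ is free.
In all cases the Hurewicz theorem gives $\tilde H_{n-1}(S)\ne0$.

Let $\kappa:S\to P$ be the canonical map to the nerve of a fine finite open cover.
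Choose a point in each member of the cover and cone off inductively along the paths $\pi[x,y]_\lambda$.
If the cover is fine enough, this defines a map $\psi:P^{(n)}\to S$ under which all simplices are small.
Given a map $a$ from a finite complex of dimension at most $n-1$ to $S$, we can push $\kappa a$ within carriers to a map $a'$ into $P^{(n-1)}$.
Then $\psi a'$ is close to $a$, and hence homotopic to it.
Therefore $\kappa_*$ is split injective on $\tilde H_{n-1}(S)$, and this group is finitely generated.

It remains to show that it is infinite cyclic.
Consider the two homotopies
\[(x,y)\mapsto([x,y]_{1-s},[x,y]_{-s}),\qquad (x,y)\mapsto(x,[(1-s)x,y]_{-1}),\]
where $x,y\in B$ and $0\le s\le1$.
Together they deform the swap $(x,y)\mapsto(y,x)$ to $\id\times\sigma$, and at every stage only $(o,o)$ is mapped to $(o,o)$.
Let $F$ be a field, and let $a,b$ be nonzero homogeneous elements of $H_*(X,X\setminus\{o\};F)\cong\tilde H_{*-1}(S;F)$.
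The K\"unneth formula gives $\pm b\otimes a=a\otimes\sigma_*b$, so $a$ and $b$ are proportional.
Thus $\tilde H_*(S;F)$ has total dimension at most one.
Any $p$-torsion in $\tilde H_{n-1}(S)$ would contribute to two degrees for $F=\Z/p$.
Hence $\tilde H_{n-1}(S)\cong\Z$, and a generator is spherical by the Hurewicz theorem.
\end{proof}

Let $g:(\bD^n,\bS^{n-1})\to(D,S)$ be the cone on a generator.
Put $\hat D:=D/S$, and write $g$ also for the induced map $\bS^n\to\hat D$.
For $0<\eta\le r$, let $c_\eta:X\to\hat D$ send $x$ to $(r/\eta)x$ if $|x|\le\eta$, and to the base point otherwise.
By the \emph{degree} of a based map $u:\hat D\wedge\bS^e\to\bS^{n+e}$ we mean the degree of $u\circ(g\wedge\id)$.

\begin{lem}\label{lem:deg}
For some $e\ge0$ there is a map $u:\hat D\wedge\bS^e\to\bS^{n+e}$ of degree one.
\end{lem}

\begin{proof}
The degrees of all such maps form a subgroup $m\Z$ of $\Z$.
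For a finite polyhedron, stable cohomotopy and cohomology agree rationally by Serre's theorem.
Since $\hat D$ is the suspension of $S$, Lemma \ref{lem:sph} therefore shows that $m\ne0$.
Suppose that a prime $p$ divides $m$, and take $u$ of degree $m$.

Let the cyclic group $C_p$ permute the factors of $B^p$ and of $(\R^n)^p=\R^n\oplus V$, where the first summand is the diagonal.
Let $\Delta\subset B^p$ be the diagonal.
We claim that $B^p\setminus\Delta$ is $(n(p-1)-2)$-connected.
Homotheties deform this space, within itself, into an arbitrarily small neighborhood of $(o,\dots,o)$.
There we use the chart
\[(x_1,\dots,x_p)\mapsto(x_1,L_{x_1}^{-1}x_2,\dots,L_{x_1}^{-1}x_p).\]
It shows that the identity of $B^p\setminus\Delta$ factors, up to homotopy, through the product of a small ball $B'$ around $o$ with $(B')^{p-1}\setminus\{(o,\dots,o)\}$.
This product is homotopy equivalent to the join of $p-1$ copies of $S$, and the claim follows.

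The unit sphere $S(V)$ is a free $C_p$-complex of dimension $n(p-1)-1$.
So there is an equivariant map $\gamma=(\gamma_1,\dots,\gamma_p):S(V)\to B^p\setminus\Delta$.
On the product of $D$ with the unit disk of $V$, consider
\[(x,sv)\mapsto\bigl(L_x(s\gamma_1(v)),\dots,L_x(s\gamma_p(v))\bigr)\qquad(v\in S(V),\ 0\le s\le1).\]
This map is equivariant for the trivial action on $D$.
Since $L_x$ is injective, only $(o,0)$ is sent to $(o,\dots,o)$.
Applying $c_\eta$ in each coordinate, with $\eta$ small, we get an equivariant map
\[\theta:\hat D\wedge\bS^V\to\hat D^{\wedge p},\]
where $\bS^V$ is the one-point compactification of $V$.
On fixed points, $\theta$ is the map $\hat D\to\hat D$ induced by $c_\eta$, which is homotopic to the identity.

The composition
\[\alpha:=u^{\wedge p}\circ(\theta\wedge\id):\hat D\wedge\bS^V\wedge(\bS^e)^{\wedge p}\to\bS^n\wedge\bS^V\wedge(\bS^e)^{\wedge p}\]
is an equivariant stable map from $\hat D$, with the trivial action, to $\bS^n$.
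Its pullback $g^*\alpha$ has degree $m$ on fixed points.
By the K\"unneth formula, $H_{np}(\hat D^{\wedge p})$ is generated by the class of $g^{\wedge p}$.
Hence the underlying degree of $g^*\alpha$ is $dm^p$ for some integer $d$.

We now use the Segal--tom Dieck splitting \cite{tD75}.
For a finite pointed complex $Y$ with trivial action, it identifies the group of equivariant stable maps $Y\to\bS^n$ naturally with
\[\{Y,\bS^n\}\oplus\{Y,\bS^n\wedge(BC_p)_+\},\]
where braces denote ordinary stable maps.
For $Y=\bS^n$ this is the Burnside ring $\Z\oplus\Z$, in which $(a,b)$ has degree $a$ on fixed points and underlying degree $a+pb$.
Project to the second summand and collapse $BC_p$ to a point.
This gives a natural map to $\{Y,\bS^n\}$ that sends $(a,b)$ to $b$.

The space $\hat D$ is compact, and spaces of equivariant maps between representation spheres are ANRs.
So $\alpha$ is pulled back from a finite complex, and the natural map above applies to it.
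We obtain a stable map $\hat D\to\bS^n$ of degree
\[\frac{dm^p-m}p=m\cdot\frac{dm^{p-1}-1}p.\]
Since $p$ divides $m$, this is not a multiple of $m$, a contradiction.
Thus $m=\pm1$.
\end{proof}

\begin{prop}\label{prop:fin}
The space $X$ has finite dimension, equal to $n$.
\end{prop}

\begin{proof}
Take $u$ as in Lemma \ref{lem:deg}, and put $k=n+1$, $l=n+e$ and $K=\bar B(o,r/2)$.
We show that every map $\phi:A\to\bS^{k+l}$ from a closed subset $A\subset K$ is null-homotopic.

Identify a closed hemisphere of $\bS^{k+l}$ with $[-1,1]^k\times[-1,1]^l$.
Let $A'$ be its preimage, write $\phi|_{A'}=(f,f')$, and put $A_0=f^{-1}(\partial[-1,1]^k)$.
Collapsing the other hemisphere shows that, up to homotopy, $\phi$ factors through
\begin{equation}\label{eq:susp}
\bar f\wedge\id:(A'/A_0)\wedge\bS^l\to\bS^k\wedge\bS^l,
\end{equation}
where $\bar f$ is induced by $f$.
It suffices to show that this based map is null-homotopic.

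For $x\in K$ and small $\eta>0$, define
\[g_x(v):=c_\eta(L_x^{-1}g(v))\qquad(v\in\bD^n).\]
If $g_x(v)$ is not the base point, then $g(v)$ is close to $x$, uniformly as $\eta\to0$.
In particular, $g_x$ induces a based map $\bS^n\to\hat D$.
Put $U_x:=u\circ(g_x\wedge\id):\bS^l\to\bS^l$.
The map $U_o$ has degree one and $K$ is contractible.
So the family $(U_x)_{x\in K}$ is homotopic to the constant family of identity maps.

Extend $f$ to a map $D\to\R^k$.
Since $k>n$, there is a map $\psi:\bD^n\to\R^k\setminus\{0\}$ within $1/4$ of $f\circ g$.
Choose $\eta$ so small that $|f(x)-\psi(v)|<1/2$ whenever $g_x(v)$ is not the base point.
Let $\beta:\R^k\to\bS^k$ collapse the complement of a ball around $0$ that has radius less than $1/2$ and misses the image of $\psi$.
Consider
\[(x,v,w)\mapsto\beta\bigl((1-s)f(x)+s\psi(v)\bigr)\wedge U_x(v\wedge w),\]
where $x\in A'$, $v\in\bD^n$, $w\in\bS^e$ and $0\le s\le1$.
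If $x\in A_0$, then $|f(x)|\ge1$, so one of the two factors is the base point.
Thus this is a based homotopy on $(A'/A_0)\wedge\bS^l$.
At $s=0$ it is homotopic to \eqref{eq:susp}, and at $s=1$ it is constant.

Hence $\phi$ is null-homotopic, and it extends over $K$ by the homotopy extension theorem.
By Alexandroff's characterization of dimension, $\dim K\le k+l$.
Homogeneity and the countable sum theorem give $\dim X\le k+l$.
So $X$ is a homology manifold by Theorem \ref{thm:known}.
Its dimension is $n$, because $H_n(X,X\setminus\{o\})\ne0$.
\end{proof}

Since $S\times\R\cong B\setminus\{o\}$, it follows that $S$ is a closed ENR homology $(n-1)$-manifold with the homology of $\bS^{n-1}$.
Also, $D$ is an orientable ENR homology $n$-manifold with collared boundary $S$.
In the next two subsections we assume $n\ge5$.
Then $g$ is a homotopy equivalence of pairs, by Whitehead's theorem.

\subsection{Disjoint disks}\label{sec:ddp}

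Call a point $z\in B(o,3r)$ \emph{transverse} to $w\in S$ if it is not on the line through $o$ and $w$.
In this case, for small $s\in\R$, let $y$ be obtained by moving $w$ away from $z$ by the signed length $s$, and put $R^z_s(w):=\pi y$.
For $s\ne0$, the points $o,w,y$ are not collinear, so $d(y,\pi y)<|s|$.
Therefore
\begin{equation}\label{eq:push}
d(z,R_s^z(w))-d(z,w)\text{ has the same sign as }s.
\end{equation}
Call an embedded arc $\alpha\subset S$ a \emph{level arc} if $d(z,\cdot)$ is constant on $\alpha$ for some $z$ that is transverse to all points of $\alpha$.

\begin{lem}\label{lem:arc}
For any $w_0\in S$ and $\eta>0$, any two distinct points of $S$ close enough to $w_0$ are joined by a level arc in $B(w_0,\eta)$.
\end{lem}

\begin{proof}
Remove the line through $o$ and $w_0$ from $B(w_0,r)$.
By Alexander duality, what remains is a nonempty connected open set.
Choose a point $y$ in it, and a compact connected subset $Z$ of it whose interior contains $y$ and $[w_0,y]_{-1}$.
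Every $z\in Z$ is transverse to all points of some fixed compact neighborhood $U$ of $w_0$ in $S$.

Let $w,w'$ be close to $w_0$, and put $\psi=d(\cdot,w)-d(\cdot,w')$.
The point $y'=[w,y]_{-1}$ lies in $Z$.
Since $w$ is between $y$ and $y'$, the triangle inequality gives $\psi(y)+\psi(y')\le0$.
So $\psi$ is not positive throughout $Z$, and by symmetry it is not negative throughout $Z$.
Hence $d(z,w)=d(z,w')$ for some $z\in Z$.

We claim that for each $\epsilon>0$ there is $\delta>0$, independent of $z\in Z$ and of $c$, with the following property.
Any two $\delta$-close points $v,v'\in U$ of the level set $E=\{x\in S\mid d(z,x)=c\}$ lie in a continuum in $E$ of diameter less than $\epsilon$.

Fix a small $s>0$.
Follow $R^z_t(v)$ for $0\le t\le s$, then the short path from $R^z_s(v)$ to $R^z_s(v')$, and then return along $R_t^z(v')$.
By \eqref{eq:push} and compactness, if $\delta$ is small, then $d(z,\cdot)>c$ on this path except at its endpoints.
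Using $-s$, we get a second path on which $d(z,\cdot)<c$ except at the endpoints.
If $s$ and $\delta$ are small, the two paths bound a singular disk in $S$ of diameter less than $\epsilon$.
The preimage of $E$ in $\bD^2$ is compact and separates the two open boundary arcs.
It therefore contains a continuum joining their two endpoints, and the claim follows.

By the claim, the locally compact space $E\cap\In U$ is locally connected.
So its connected open subsets are arcwise connected.
The claim also shows that $w$ and $w'$ lie in the same component of $E\cap\In U\cap B(w_0,\eta)$ if they are close enough to $w_0$.
\end{proof}

\begin{lem}\label{lem:off}
Every map $\bD^2\to S$ can be approximated by maps that miss a given level arc $\alpha$.
\end{lem}

\begin{proof}
Let $z$ be as in the definition of a level arc.
Let $w\in\alpha$, and let $V$ be a neighborhood of $w$ in $S$.
Fix $s>0$ so small that $R_t^z(w)\in\In V$ for $|t|\le s$.
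For a small ball $B'$ around $w$ in $X$, put $Y:=B'\setminus\pi^{-1}(\alpha)$.
The ball $B'$ is contractible, and we have removed a closed subset of dimension at most $2\le n-3$.
By Alexander duality, $Y$ is path-connected and $H_1(Y)=0$.

By \eqref{eq:push}, $Y$ is covered by the two open sets
\[O_\pm:=\{x\in Y\mid R^z_{\pm t}(\pi x)\notin\alpha\text{ for all }0\le t\le s\}.\]
On $O_\pm$, the map $\pi:Y\to V\setminus\alpha$ is homotopic to $R^z_{\pm s}\circ\pi$.
The latter is null-homotopic in $V\setminus\alpha$ if $B'$ is small, because $R^z_{\pm s}(w)\notin\alpha$.
By Lemma \ref{lem:free}, the map $\pi_1(Y)\to\pi_1(V\setminus\alpha)$ factors through a free group.
Since $\pi_1(Y)$ is perfect, this map is trivial.

Thus every map of $\bS^0$ or $\bS^1$ into $(S\cap B')\setminus\alpha$ is null-homotopic in $V\setminus\alpha$.
Moreover, $\alpha$ is nowhere dense in $S$.
We can therefore triangulate $\bD^2$ finely and move its vertices, edges and triangles off $\alpha$ in turn.
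\end{proof}

\begin{prop}\label{prop:ddp}
The space $B\setminus\{o\}\cong S\times\R$ has the disjoint disks property.
\end{prop}

\begin{proof}
By Lemma \ref{lem:arc}, any path in $S$ can be approximated by one whose image is a finite union of level arcs.
By Lemma \ref{lem:off}, a singular disk can be moved off these arcs one at a time, each move being so small that the earlier ones are not spoiled.
So $S$ has the disjoint arc-disk property, and Theorem \ref{thm:dav} applies.
\end{proof}

\subsection{Resolvability}\label{sec:res}

For $x\in D$ and $w\in S$, put
\[\ell_x(w):=d(x,w)-r,\qquad\ell'_x(w):=-\ell_x(\sigma w).\]
Since $d(w,\sigma w)=2r$, the triangle inequality gives
\begin{equation}\label{eq:odd}
\ell'_x\le\ell_x.
\end{equation}
In Euclidean space the two functions agree to first order in $x$.
This fails in a general G-space, but the next lemma is a sufficient substitute.

\begin{lem}\label{lem:tau}
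For $|x|\le r/10$ there are a map $\tau_x:S\to S$ and two homotopies $H_{x,s}$, $H'_{x,s}$ from the identity to $\tau_x$, all continuous in $x$, such that
\[\ell_x\circ\tau_x\le\ell'_x,\qquad\ell_x\circ H_{x,s}\le\ell_x,\qquad\ell'_x\circ H'_{x,s}\le\ell'_x.\]
For $x=o$, both homotopies are stationary.
\end{lem}

\begin{proof}
Let $w\in S$ and $u=\sigma w$.
For $0\le s\le d(x,w)$, put $b=\min\{s,3r/4\}$.
Move $w$ toward $x$ by $s$, and then away from $u$ by $s-b$, to get a point $y_s$.
Then
\[d(x,y_s)\le d(x,w)-b,\qquad d(u,y_s)\ge2r-b.\]
The second inequality gives $|y_s|\ge r-b$.
If $s\le3r/4$, then $|y_s|\le r+b$.
If $s>3r/4$, the first inequality gives $|y_s|\le r/4+2|x|<r/2$.
In both cases $d(y_s,\pi y_s)\le b$.
Hence $H_{x,s}(w):=\pi y_s$ satisfies $d(x,H_{x,s}(w))\le d(x,w)$.

Let $z$ be the last point $y_{d(x,w)}$, and put $\tau_x(w):=\pi z$.
Then $0<|z|<r/2$, and $x$ lies between $u$ and $z$.
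So $|z|\ge d(u,x)+d(x,z)-r$, and
\[d(x,\pi z)\le d(x,z)+r-|z|\le2r-d(x,u).\]
This is the inequality $\ell_x(\tau_x(w))\le\ell'_x(w)$.

Finally, $d(u,z)\ge2r-3r/4>r$, so $u\ne\pi z$.
Put $H'_{x,s}(w):=\sigma\Phi_s(z,u)$, which is a path from $w$ to $\pi z$.
By Lemma \ref{lem:phi},
\[d(x,\Phi_s(z,u))\ge d(z,u)-d(z,x)=d(x,u),\]
which is the third inequality.
If $x=o$, all the points $y_s$ lie on $ow$, so both paths are constant.
It remains only to rescale the parameter intervals to $[0,1]$.
\end{proof}

Recall the odd map $h:S\to\bS^{N-1}$ from \eqref{eq:h}.
We next fix a sequence of scales.

\begin{lem}\label{lem:eps}
For each integer $j\ge10$ there is $0<\epsilon_j<r/j^2$ with the following property.
Suppose that $|x|=r/j$, that $t\in\R^N$ with $|t|\le j$, and that $w\in S$ satisfies $\ell_x(w)\ge\epsilon_j\langle t,h(w)\rangle$.
Then $w\ne\pi x$, and every point $w'=\Phi_s(x,w)$ satisfies
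\[\ell_x(w')\ge\epsilon_j\bigl(\langle t,h(w')\rangle-1/j\bigr).\]
\end{lem}

\begin{proof}
We have $w\ne\pi x$ because $\ell_x(\pi x)=-r/j<-j\epsilon_j$.
Fix $j$, and suppose that the last inequality has counterexamples for a sequence of values $\epsilon\to0$.
Since $\ell_x(w)\le\ell_x(w')$, they satisfy
\[-j\epsilon\le\ell_x(w)\le\ell_x(w')\le j\epsilon,\qquad\langle t,h(w')-h(w)\rangle>1/j.\]
Pass to a convergent subsequence.
In the limit $\ell_x(w)=\ell_x(w')=0$, so $w$ is neither $\pi x$ nor $\sigma\pi x$.
The strict inequality in Lemma \ref{lem:phi} then forces $s=0$.
Thus $w'=w$ in the limit, a contradiction.
\end{proof}

We now define the transform.
Let $M=(M_j)_{j\ge10}$ be a sequence of compact oriented ENR homology $m$-manifolds with collared boundary, equipped with maps $f_j:M_j\to D$.
A single map is regarded as a constant sequence.
For $a\in M_j$, put $x(a):=\frac1jf_j(a)$.
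Suppressing the index $j$, define
\begin{align*}
W&:=M\times D\times\R^N,\\
A_+&:=\{(a,w,t)\in M\times S\times\R^N\mid\ell_{x(a)}(w)\ge\epsilon_j\langle t,h(w)\rangle\},\\
A_-&:=\{(a,w,t)\in M\times S\times\R^N\mid\ell_{x(a)}(w)\le\epsilon_j\langle t,h(w)\rangle\}.
\end{align*}
We control these spaces by the projection to $\R^N$, and put
\[T(M):=C(W,A_+).\]
Let $\sigma$ act on $W$ through the factor $D$.
Since $h$ is odd, \eqref{eq:odd} gives
\[\sigma A_+=\{(a,w,t)\in M\times S\times\R^N\mid\ell'_{x(a)}(w)\le\epsilon_j\langle t,h(w)\rangle\}\supset A_-.\]

Each of $A_+$, $A_-$ and $\sigma A_+$ is a bundle of closed half-spaces over $M\times S$.
So they are ENR homology manifolds with collared boundary, and the usual excisions apply.
Let $P_+$, $P_-$ and $P'$ be the fiberwise nearest-point retractions of $M\times S\times\R^N$ onto these three sets.

Put $W_\partial:=\partial M\times D\times\R^N$.
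Then $\partial W=W_\partial\cup A_+\cup\sigma A_+$.
Hence the pairing
\[(\alpha,\beta)\mapsto\langle\alpha\cup\sigma^*\beta,[W]\rangle\]
makes $(T(M),T(\partial M))$ into a controlled pair of dimension $d=m+n+N$.
At the chain level, the structure is obtained by applying the diagonal approximation and then $\id\otimes\sigma$ to the fundamental chain.
The involution $\sigma$ is free on $S$, so it has degree $(-1)^n$ by the Lefschetz theorem.
The pair is therefore $(-1)^n$-symmetric.

\begin{lem}\label{lem:poin}
The pair $(T(M),T(\partial M))$ is a Poincar\'e pair.
If $f_j(M_j)\subset S$ for all $j$, then $T(M)$ is contractible.
\end{lem}

\begin{proof}
The duality map is the composition
\[C(W,A_+\cup W_\partial)^{d-*}\xrightarrow{\ \cap[W]\ }C(W,A_-)\longrightarrow C(W,\sigma A_+)\xrightarrow{\ \sigma\ }T(M).\]
The first map is an equivalence by Poincar\'e--Lefschetz duality, and the last is an isomorphism.
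So it suffices to show that the inclusion $A_-\subset\sigma A_+$ is a controlled homotopy equivalence.

Write $x=x(a)$, and recall that $|x|\le r/j$.
The homotopies of Lemma \ref{lem:tau} are stationary for $x=o$.
Hence they change $h(w)$ by at most some $\omega_j$, with $\omega_j\to0$.
By the three inequalities of that lemma, the following hold.
\begin{itemize}
\item If $(a,w,t)\in\sigma A_+$, then $P_-$ moves $(a,\tau_xw,t)$ by at most $|t|\omega_j$.
\item If $(a,w,t)\in A_-$, then $P_-$ moves $(a,H_{x,s}w,t)$ by at most $|t|\omega_j$.
\item If $(a,w,t)\in\sigma A_+$, then $P'$ moves $(a,H'_{x,s}w,t)$ by at most $|t|\omega_j$.
\end{itemize}
The first statement shows that $(a,w,t)\mapsto P_-(a,\tau_xw,t)$ is a controlled map $\sigma A_+\to A_-$.
The second gives a controlled homotopy from the identity of $A_-$ to the restriction of this map.
The third gives a controlled homotopy from the identity of $\sigma A_+$ to $P'(a,\tau_xw,t)$.
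Continue it by the linear homotopy to $P_-(a,\tau_xw,t)$ within the half-space.
This proves the first assertion.

Now suppose that $f_j(M_j)\subset S$, so that $|x|=r/j$.
The projection $W\to M\times\R^N$ is a controlled homotopy equivalence.
It suffices to prove the same for its restriction to $A_+$.
We have $\ell_x(\sigma\pi x)=r/j>j\epsilon_j$, so $(a,t)\mapsto(a,\sigma\pi x,t)$ is a section over $|t|\le j$.
The homotopy $P_+(a,\Phi_s(x,w),t)$ deforms the part of $A_+$ over $|t|\le j$ onto this section.
By Lemma \ref{lem:eps}, it displaces $t$ by at most $1/j$.
\end{proof}

Suppose that $f_j(\partial M_j)\subset S$ and $m\equiv n\bmod4$.
By Lemma \ref{lem:poin}, the boundary $T(\partial M)$ is contractible.
So $T(M)$ is a $(-1)^n$-symmetric Poincar\'e complex, and $d-2n\equiv N\bmod4$.
Section \ref{sec:sig} therefore gives an invariant
\[\sig(M):=\sig T(M)\in\Lambda.\]

\begin{lem}\label{lem:inv}
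This invariant has the following properties.
\begin{enumerate}
\item It is unchanged if each $(M_j,\partial M_j)\to(D,S)$ is changed by an oriented bordism of pairs.
\item If $F$ is a closed oriented manifold of dimension divisible by $4$, then $\sig(M\times F)=\sign(F)\sig(M)$.
\item For such $F$, there are $\delta_j>0$ with the following property.
If $u_j:(M_j,\partial M_j)\to(D,S)\times F$ are $\delta_j$-equivalences over $D$ of degree one, and $f_j$ is the first component of $u_j$, then $\sig(M)=\sig(D\times F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Z$ be a sequence of bordisms, so that $\partial Z=M\cup Z_0\cup(-M')$ with $Z_0$ mapped to $S$.
By Lemma \ref{lem:poin}, $T(\partial Z)$ is null-cobordant, and $T(Z_0)$, $T(\partial M)$ and $T(\partial M')$ are contractible.
Hence $T(\partial Z)$ is equivalent to the difference of $T(M)$ and $T(M')$.

(2) By the Eilenberg--Zilber theorem, $T(M\times F)$ is the product of $T(M)$ with the real symmetric Poincar\'e complex of $F$.
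The cobordism class of the latter is determined by $\sign(F)$.

(3) The maps $u_j\times\id$ preserve the control, the involution, the sets $A_+$ and $W_\partial$, and the fundamental classes.
So they induce a map of symmetric complexes, and we must show that it is an equivalence.
Choose $\delta_j$ so that $d(y,y')<\delta_j$ implies $d(\frac1jy,\frac1jy')<\epsilon_j/j$ for $y,y'\in D$.
Whenever the homotopy inverse of $u_j$, or a stage of one of the two homotopies, sends $a$ to $a'$, lift it by
\[(a,sw,t)\mapsto\Bigl(a',\ sw,\ t+\frac s{\epsilon_j}\bigl(\ell_{x(a')}(w)-\ell_{x(a)}(w)\bigr)h(w)\Bigr),\]
where $w\in S$ and $0\le s\le1$.
These lifts preserve $A_+$, are compatible with composition, and displace $t$ by less than $1/j$.
Thus $u_j\times\id$ is a controlled homotopy equivalence of the pairs $(W,A_+)$.
\end{proof}

So far we have varied $w$ with $x$ fixed.
The following computation varies $x$ with $w$ fixed.

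\begin{lem}\label{lem:one}
For the identity map of $D$, the invariant $\sig(D)$ is represented by a sequence of signs $\pm1$.
\end{lem}

\begin{proof}
By the proof of Lemma \ref{lem:poin}, $T(D)\simeq C(W,A_-)$.
Put $\rho=r/j$.
In the coordinate $x=x(a)$, the fiber of the projection $A_-\to S\times\R^N$ over $(w,t)$ is the lens
\[\bar B(o,\rho)\cap\bar B\bigl(w,r+\epsilon_j\langle t,h(w)\rangle\bigr).\]
For $|t|\le j$, it contains the point $\frac1jw$.

We contract the lens to this point, continuously in $(w,t)$.
For $0\le s\le d(x,w)$, move $x$ toward $w$ by $s$, and then toward $o$ by $s$, stopping at $o$ if it is reached.
By the triangle inequality, the resulting point is no farther than $x$ from either $o$ or $w$.
So it remains in the lens.
For $s=d(x,w)$ it lies on the segment $ow$.
This segment meets the lens in an interval, and we slide along that interval to $\frac1jw$.

Thus $A_-\to S\times\R^N$ is a controlled homotopy equivalence.
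So is the projection $W\to D\times\R^N$ that forgets $a$.
Consequently,
\[T(D)\simeq C(D\times\R^N,S\times\R^N),\]
which is equivalent to $C(\R^N)$ shifted by $n$.
Lemma \ref{lem:unit} completes the proof.
\end{proof}

\begin{prop}\label{prop:res}
The resolution obstruction $q=q(B)$ vanishes.
\end{prop}

\begin{proof}
The homotopy equivalence $g:(\bD^n,\bS^{n-1})\to(D,S)$, with trivial bundles, is a degree one normal map.
Its controlled surgery obstruction is $q\in H_n(D,S;\mathbb L)=L_0(\Z)=\Z$.

Let $V$ be the connected sum of $\CP^4$ with $|q|$ copies of the closed topological $E_8$-manifold of dimension $8$.
Orient these copies so that the collapse $V\to\CP^4$ is a normal map with surgery obstruction $-q$.
Then $\sign(V)=1-8q$.
Consider the composition
\[\bD^n\times V\to\bD^n\times\CP^4\xrightarrow{\ g\times\id\ }D\times\CP^4.\]
By the product formula, the two maps have controlled obstructions $-q$ and $q$ in $H_{n+8}(D,S;\mathbb L)=L_8(\Z)=\Z$.
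So the obstruction of the composition is zero.

Let $\delta_j$ be as in Lemma \ref{lem:inv}(3) for $F=\CP^4$.
By Theorem \ref{thm:surg}, for each $j$ the composition is bordant, as a map of pairs, to a $\delta_j$-equivalence $M_j\to D\times\CP^4$.
Lemma \ref{lem:inv} now gives
\[\sig(D)=\sig(D\times\CP^4)=\sig(M)=\sig(\bD^n\times V)=(1-8q)\sig(\bD^n)\]
in $\Lambda$.
By Lemma \ref{lem:one}, it follows that $1-8q$ divides a power of $2$.
Since it is odd, it equals $\pm1$.
Hence $q=0$.
\end{proof}

\subsection{Manifoldness}\label{sec:mani}

We can now assemble the three steps.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:fin}, $X$ has finite dimension $n$.
If $n\le4$, then $X$ is a manifold by Theorem \ref{thm:known}.

Suppose that $n\ge5$.
Then $B\setminus\{o\}$ is a connected ENR homology $n$-manifold.
It has the disjoint disks property by Proposition \ref{prop:ddp}, and its resolution obstruction vanishes by Proposition \ref{prop:res}.
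By Theorem \ref{thm:eq}, it is a topological manifold.
Since it is open in the homogeneous space $X$, every point of $X$ is a manifold point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:glo}]
We use an argument from \cite[Section 3]{FGconv}.
Let $Y$ be either the ball $B$ or a straight G-space containing $o$.
In both cases, $Y$ is an open cone with vertex $o$.
By Theorem \ref{thm:main}, $o$ has a relatively compact open neighborhood in $Y$ that is homeomorphic to $\R^n$.
Radial homeomorphisms of $Y$ expand this neighborhood to contain any given compact subset.
So $Y$ is an increasing union of open $n$-cells, and it is homeomorphic to $\R^n$ by Brown's theorem \cite{Br61}.
\end{proof}

We have shown that $S\times\R$ is a manifold and that $S$ is a homotopy sphere.
Our argument leaves the following question open.

\begin{ques}\label{ques:sph}
Is every sufficiently small metric sphere in a G-space homeomorphic to a standard sphere?
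\end{ques}

\end{document}
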